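\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\e}{\varepsilon}
\newcommand{\bb}{\beta_1^{(2)}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{On finitely presented covers of groups with positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group with positive first $\ell^2$-Betti number. We prove that every finitely presented group mapping onto $G$ is $SQ$-universal and admits a general type action on a hyperbolic space whose loxodromic elements are WPD modulo the kernel. Moreover, either $G$ is acylindrically hyperbolic, or the kernel of every such epimorphism maps onto a non-cyclic free group.
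\end{abstract}

\section{Introduction}

Groups with positive first $\ell^2$-Betti number $\bb$ behave in many respects as if they were negatively curved. Osin \cite{Osi15} explained this for finitely presented groups that map onto $\mathbb Z$, by showing that they are acylindrically hyperbolic. He asked whether the map to $\mathbb Z$ can be dispensed with.

For finitely generated groups no such explanation seems possible at first. Among those with $\bb>0$ there are torsion groups \cite{Osi09}, residually finite torsion groups \cite{LO}, and simple groups \cite{OT}. These examples are built by imposing infinitely many relations, one after another, on groups that do have hyperbolic features. We show that this reflects a general law: \emph{finitely many relations of a group with $\bb>0$ never suffice to destroy negative curvature.}

A \emph{cover} of a group $G$ is a group $\Gamma$ together with an epimorphism $\Gamma\to G$. Suppose that $\Gamma$ acts on a hyperbolic space $(Z,d)$ and $N\lhd\Gamma$. We call a loxodromic element $h$ \emph{WPD modulo $N$} if for all $z\in Z$ and $\e>0$ there is $n$ such that the set
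$$
\{k\in\Gamma\mid d(z,kz)\le\e,\ d(h^nz,kh^nz)\le\e\}
$$
meets only finitely many cosets of $N$. For $N=\{1\}$ this is the WPD condition of Bestvina and Fujiwara \cite{BF}. Recall also that $\Gamma$ is \emph{$SQ$-universal} if each countable group is a subgroup of some quotient of $\Gamma$.

\begin{thm}\label{main}
Let $G$ be a finitely generated group with $\bb(G)>0$, and let $\Gamma$ be a finitely presented cover of $G$ with kernel $N$.
\begin{enumerate}
\item[(a)] $\Gamma$ admits a general type action on a hyperbolic space such that every loxodromic element is WPD modulo $N$.
\item[(b)] $\Gamma$ is $SQ$-universal.
\end{enumerate}
\end{thm}

Nothing is assumed about $\bb(\Gamma)$ or about $N$. The cover $F_2\times\mathbb Z\to F_2$ shows that $\Gamma$ itself need not be acylindrically hyperbolic. It need not be large either, as one sees from $\Gamma=G=S\ast S$ with $S$ infinite, finitely presented and simple. The torsion and simple groups mentioned above show that both parts fail for finitely generated covers.

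Part (b) comes from a dichotomy: if $G$ itself is not negatively curved, then it is very far from being finitely presented.

\begin{thm}\label{dich}
Let $G$ be a finitely generated group with $\bb(G)>0$ that is not acylindrically hyperbolic. Then the following hold for every finitely presented cover $\Gamma$ of $G$ with kernel $N$.
\begin{enumerate}
\item[(a)] There is an epimorphism $\psi\colon N\to F_2$ such that, for every finitely generated $L\le N$, the group $\psi(\gamma L\gamma^{-1})$ is cyclic for all $\gamma\in\Gamma$ outside finitely many cosets of $N$.
\item[(b)] For every $2$-generated non-abelian simple group $S$, there is $M\lhd\Gamma$ contained in $N$ such that $\Gamma/M$ has a normal subgroup isomorphic to a direct sum of infinitely many copies of $S$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor1}
Let $G$ be a finitely generated group with $\bb(G)>0$. If the kernel of some finitely presented cover of $G$ does not map onto $F_2$, then $G$ is acylindrically hyperbolic. This applies if $G$ is finitely presented or, more generally, of type $FP_2$ over some non-zero commutative ring.
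\end{cor}

In particular, the question from \cite{Osi15} has a positive answer. Read in the opposite direction, Theorem \ref{main} is a vanishing theorem for all quotients of a group at once.

\begin{cor}\label{cor2}
Let $\Gamma$ be a finitely presented group. Suppose that $\Gamma$ has no non-cyclic free subgroups, or has only countably many normal subgroups, or has no general type action on a hyperbolic space. Then $\bb(G)=0$ for every quotient $G$ of $\Gamma$.
\end{cor}

For example, none of the torsion groups from \cite{Osi09,LO} is a quotient of a finitely presented torsion group. There is also a geometric formulation.

\begin{cor}\label{cor3}
If some regular covering of a closed connected Riemannian manifold carries a non-constant harmonic function of finite Dirichlet energy, then the fundamental group of the manifold is $SQ$-universal.
\end{cor}

The study of finitely presented covers goes back to Bieri and Strebel \cite{BS}, who found free subgroups in those of infinitely presented metabelian groups. Benli, Grigorchuk and de la Harpe \cite{BGH} survey the subject and treat many self-similar groups.

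Our method is closest to OpenAI's proof of the Singer conjecture in dimension four \cite{OAI}. Assuming that a $4$-dimensional Poincar\'e duality group has $\bb>0$, that paper constructs a convergence action from a function of finite energy. We take from it Lemma \ref{pot} and the idea of using square-summability to control translated level sets. Since non-elementary convergence groups are acylindrically hyperbolic \cite{Sun}, that method already points to the finitely presented case of Corollary \ref{cor1}, and we do not regard this case as our main contribution.

In \cite{OAI} the function lives on a simply connected complex, which forces its level sets to be connected. For an infinitely presented group $G$ there is no simply connected complex with a free cocompact action, and the level sets may fall apart. The new point is that their components can be used in two ways. Lifted to the universal cover, they give a hyperbolic space for $\Gamma$. Downstairs, they either separate, and then $G$ is acylindrically hyperbolic, or they do not, and then a Borel--Cantelli argument gives the homomorphism $\psi$.

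\section{Preliminaries}

Hyperbolic spaces are assumed to be geodesic and actions on them isometric. An action has \emph{general type} if there are two loxodromic elements with disjoint pairs of fixed points at infinity. By Gromov's classification \cite[Section 8.2]{Gro}, if $h$ is loxodromic and the action is not of general type, then a subgroup of index at most $2$ containing $h$ fixes one of the two endpoints of $h$.

We use one more standard fact. Given a loxodromic $h$ and a point $o$, there is $\e>0$ such that every isometry $k$ fixing the attracting endpoint of $h$ satisfies
\begin{equation}\label{ray}
d(h^mkh^jo,\,h^jo)\le\e\quad\text{for some $m=m(k)$ and all sufficiently large $j$.}
\end{equation}
Indeed, the quasi-geodesic rays $(h^jo)$ and $(kh^jo)$ eventually fellow travel with a constant independent of $k$, and $d(h^io,h^jo)$ differs by a bounded amount from $|i-j|$ times the translation length of $h$.

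\begin{thm}[{\cite[Theorem 1.2]{Osi16}, \cite[Theorem 2.33]{DGO}}]\label{AH}
A group that is not virtually cyclic and acts on a hyperbolic space with a loxodromic WPD element is acylindrically hyperbolic. Acylindrically hyperbolic groups are $SQ$-universal.
\end{thm}

The next theorem is obtained by passing to the injective hull.

\begin{thm}[Lang {\cite[Propositions 1.3 and 3.7]{Lang}}]\label{Lang}
Let $(W,d)$ be a metric space, and suppose that there is a constant $C$ such that
$$
d(x,y)+d(z,w)\le\max\{d(x,w)+d(z,y),\ d(x,z)+d(w,y)\}+C
$$
for all $x,y,z,w\in W$. Then $W$ embeds isometrically in a hyperbolic space to which every isometric action on $W$ extends.
\end{thm}

\begin{thm}[Cheeger--Gromov \cite{CG}, Peterson--Thom {\cite[Corollary 2.4]{PT}}]\label{PT}
If $G$ is a countable group with $\bb(G)>0$, then $G$ is non-amenable and $H^1(G,\ell^2(G))\ne0$.
\end{thm}

\begin{thm}[Goryushkin \cite{Gor}, Schupp \cite{Sch}]\label{simple}
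Every countable group embeds in a $2$-generated non-abelian simple group.
\end{thm}

\section{Proofs}

Throughout this section, $G$, $\Gamma$ and $N$ are as in Theorem \ref{main}. Choose a finite connected simplicial complex of dimension at most $2$ with fundamental group $\Gamma$. Let $\widetilde X$ be its universal cover and let $X=\widetilde X/N$. Then $G$ acts freely and cocompactly on $X$, and $\pi_1(X)=N$. Let $V$ be the vertex set of $X$. The \emph{energy} of $\xi\colon V\to\mathbb R$ is the sum $\mathcal E(\xi)$ of $(\xi(v)-\xi(w))^2$ over all edges $[v,w]$.

\begin{lem}[cf.\ \cite{OAI}]\label{pot}
There are an edge $e=[a,b]$ of $X$ and a function $f\colon V\to[0,1]$ of finite energy, with $f(a)=0$ and $f(b)=1$, such that:
\begin{enumerate}
\item[(a)] $f$ has no limit at infinity;
\item[(b)] for every $t\in(0,1)\setminus f(V)$, the sets $\{f<t\}$ and $\{f>t\}$ span connected subgraphs.
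\end{enumerate}
\end{lem}

\begin{proof}
Functions of finite energy modulo constants form a Hilbert space $\mathcal D$. As $G$ is non-amenable, there is $C$ such that $\|\xi\|_2^2\le C\mathcal E(\xi)$ for all finitely supported $\xi$. Hence the image $\mathcal D_0$ of $\ell^2(V)$ is closed in $\mathcal D$. If $\xi$ has finite energy and tends to $0$ at infinity, we can apply the same inequality to ${\rm sign}(\xi)\max\{|\xi|-\e,0\}$ and let $\e\to0$. Thus every function of finite energy with a limit at infinity represents an element of $\mathcal D_0$.

By Theorem \ref{PT}, there is a non-inner cocycle $c$ with values in the real right regular representation of $G$. Put $\varphi(g)=c(g)(1)$. Then $c(g)(x)=\varphi(xg)-\varphi(x)$, and $\varphi$ is not the sum of a constant and an $\ell^2$ function. Copying $\varphi$ onto each $G$-orbit in $V$ gives an element of $\mathcal D\setminus\mathcal D_0$.

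For an edge $e=[a,b]$, let $r_e\in\mathcal D$ represent the functional $\xi\mapsto\xi(b)-\xi(a)$. These vectors span a dense subspace of $\mathcal D$, so $r_e\notin\mathcal D_0$ for some $e$. The vector $r_e/\|r_e\|^2$ is represented by the unique function $f$ of least energy with $f(a)=0$ and $f(b)=1$. Truncation does not increase energy, so $0\le f\le1$. Since $r_e\notin\mathcal D_0$, we have (a).

Suppose that the subgraph spanned by $\{f>t\}$ has a component not containing $b$. Redefining $f$ to be $t$ on this component preserves $f(a)$ and $f(b)$ and strictly decreases the energy, which is impossible. The set $\{f<t\}$ is treated in the same way.
\end{proof}

Extend $f$ affinely over simplices and put $(gf)(x)=f(g^{-1}x)$. We write $\osc_C\xi=\sup_C\xi-\inf_C\xi$. Since $f$ has finite energy, for every compact $C\subseteq X$ we have
\begin{equation}\label{l2}
\sum_{g\in G}(\osc_{gC}f)^2<\infty .
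\end{equation}
Let $D_g\subseteq[0,1]^2$ be the image of $X$ under the map $(f,gf)$. Summing over all simplices $\Delta$ of $X$, we get
\begin{equation}\label{area}
{\rm Area}(D_g)\le\sum_\Delta\osc_\Delta f\cdot\osc_{g^{-1}\Delta}f\longrightarrow0\quad\text{as }g\to\infty,
\end{equation}
because the sum is a matrix coefficient of a multiple of the regular representation.

Let $(Q,Y)$ denote either of the pairs $(\Gamma,\widetilde X)$ and $(G,X)$, with the natural maps $\pi\colon Q\to G$ and $p\colon Y\to X$. For $\gamma\in Q$, we write $\gamma\to\infty$ if $\pi(\gamma)$ leaves every finite subset of $G$. Fix a lift $\tilde e=[o,o']$ of $e=[a,b]$ to $Y$.

A number $t\in(0,1)\setminus f(V)$ is called \emph{regular}. For such $t$, let $\tau_t$ be the component of the level set $\{f\circ p=t\}$ that meets $\tilde e$. This is a two-sided track in the sense of Dunwoody \cite{Dun}: it contains no vertices, and meets an edge in at most one point and a triangle in at most one segment. If $\tau_t$ separates $Y$, its complement has exactly two components, $H_t^-\ni o$ and $H_t^+\ni o'$. Otherwise some edge loop crosses $\tau_t$ exactly once. Counting crossings modulo $2$ shows that the latter cannot happen in a simply connected complex. Therefore the condition
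\begin{equation}\tag{$*$}
\text{$\tau_t$ separates $Y$ for almost all $t\in(0,1)$}
\end{equation}
holds for $Y=\widetilde X$. For $Y=X$ it may or may not hold.

\begin{prop}\label{action}
If $(*)$ holds, then $Q$ admits a general type action on a hyperbolic space such that every loxodromic element is WPD modulo $\ker\pi$.
\end{prop}

We prove this through four lemmas, in all of which $(*)$ is assumed. Let $T$ be the set of regular $t$ for which $\tau_t$ separates $Y$. If $s<t$ belong to $T$, then $\tau_s$ and $\tau_t$ are disjoint connected sets that cross $\tilde e$ in this order. Hence $H_t^+\cup\tau_t\subseteq H_s^+$ and $H_s^-\cup\tau_s\subseteq H_t^-$. Define $u\colon Y\to[0,1]$ by
$$
u(y)=\sup\{t\in T\mid y\in H_t^+\},
$$
where $\sup\emptyset=0$. For $t\in T$, we have $u\le t$ on $H_t^-$, $u=t$ on $\tau_t$, and $u\ge t$ on $H_t^+$. A connected set $C\subseteq Y$ meets $\tau_t$ whenever $t\in T$ lies strictly between two values of $u$ on $C$. It follows that
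\begin{equation}\label{osc}
\osc_Cu\le\osc_{p(C)}f\quad\text{for every connected }C\subseteq Y.
\end{equation}
In particular, $u$ is $1$-Lipschitz along edges, which we take to have length $1$. Put $u_\gamma(y)=u(\gamma^{-1}y)$. By (\ref{l2}) and (\ref{osc}), for every compact $C\subseteq Y$,
\begin{equation}\label{flat}
\osc_Cu_\gamma\to0\quad\text{and}\quad\osc_{\gamma C}u\to0\quad\text{as }\gamma\to\infty.
\end{equation}

\begin{lem}\label{cross}
For every $\delta>0$ there is a finite set $F(\delta)\subseteq G$ such that, whenever $\pi(\gamma)\notin F(\delta)$, every $y\in Y$ satisfies
$$
|u(y)-u(\gamma o)|\le\delta\quad\text{or}\quad|u_\gamma(y)-u_\gamma(o)|\le\delta.
$$
\end{lem}

\begin{proof}
Let $\eta=\delta/3$ and $g=\pi(\gamma)$. By (\ref{area}) and (\ref{flat}), for all but finitely many $g$ we have
$$
{\rm Area}(D_g)<\eta^2,\qquad\osc_{\tilde e}u_\gamma<\eta,\qquad\osc_{\gamma\tilde e}u<\eta.
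$$
Put $c=u(\gamma o)$ and $c'=u_\gamma(o)$, and suppose that $y$ violates both inequalities.

Let $\ell(s)$ be the measure of the slice $\{t\mid(s,t)\in D_g\}$. The set of $s$ with $\ell(s)\ge\eta$ has measure less than $\eta$. Since $|u(y)-c|>3\eta$, there is $s\in T$ strictly between $c$ and $u(y)$ such that $|s-c|>2\eta$ and $\ell(s)<\eta$. The interval $(gf)(p(\tau_s))$ lies in the slice over $s$, so (\ref{osc}) gives $\osc_{\tau_s}u_\gamma<\eta$. As $\tau_s$ meets $\tilde e$, we obtain
$$
|u_\gamma-c'|<2\eta\quad\text{on }\tau_s.
$$
Symmetrically, there is $t\in T$ strictly between $c'$ and $u_\gamma(y)$ such that $|t-c'|>2\eta$ and
$$
|u-c|<2\eta\quad\text{on }\gamma\tau_t.
$$

Let $H$ and $H'$ be the components of $Y\setminus\tau_s$ and $Y\setminus\gamma\tau_t$ containing $y$. Then $|u-c|>2\eta$ on $\overline H$, and $|u_\gamma-c'|>2\eta$ on $\overline{H'}$. Hence $\overline H$ misses $\gamma\tau_t$ and $\overline{H'}$ misses $\tau_s$, so the open set $H\cap H'$ has empty boundary. It contains $y$ but not $o$, contradicting the connectedness of $Y$.
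\end{proof}

\begin{lem}\label{NS}
There are numbers $c^-<c^+$ and a sequence $\gamma_n\to\infty$ in $Q$ such that $u(\gamma_no)\to c^+$ and $u(\gamma_n^{-1}o)\to c^-$.
\end{lem}

\begin{proof}
By Lemma \ref{pot}(a), there are $s<t$ in $T$ such that $\{f<s\}$ and $\{f>t\}$ both contain infinitely many vertices. By Lemma \ref{pot}(b), a vertex of the first set is joined to $a$ by a path on which $f<s$, and therefore has a lift in $H_s^-$. Likewise, every vertex of the second set has a lift in $H_t^+$. There are finitely many $Q$-orbits of vertices in $Y$. Using (\ref{flat}), we conclude that $u(\gamma o)$ has two cluster values $c_0<c_1$ as $\gamma\to\infty$.

Write $\approx$ if the difference of the two sides tends to $0$ as $\gamma\to\infty$. If the lemma fails, then $u(\gamma o)\approx u(\gamma^{-1}o)$. Combining this with (\ref{flat}) gives, for every fixed $k\in Q$,
$$
u_k(\gamma o)=u(k^{-1}\gamma o)\approx u(\gamma^{-1}ko)\approx u(\gamma^{-1}o)\approx u(\gamma o).
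$$
Let $\delta=(c_1-c_0)/4$. Choose $k$ with $\pi(k)\notin F(\delta)$ such that both $u(ko)$ and $u_k(o)=u(k^{-1}o)$ are within $\delta$ of $c_0$. Then choose $y=\gamma o$ such that both $u(y)$ and $u_k(y)$ are within $\delta$ of $c_1$. This contradicts Lemma \ref{cross}.
\end{proof}

We now use annuli, following Bowditch \cite{Bow}. An \emph{annulus} is a pair $A=(A^-,A^+)$ of disjoint subsets of $Y$, called its \emph{sides}, and $-A=(A^+,A^-)$. It \emph{separates $x$ from $y$} if $x\in A^-$ and $y\in A^+$. We write $A_1<A_2$ if $A_1^+\cup A_2^-=Y$. This implies $A_1^-\subseteq A_2^-$ and $A_2^+\subseteq A_1^+$, so the relation is transitive. A \emph{chain} is a sequence $A_1<\dots<A_n$. Two annuli \emph{cross} if each side of the first meets each side of the second.

Put $\eta=(c^+-c^-)/4$ and consider the annulus $B$ with sides
$$
B^-=\{u\le c^-+\eta\}\ni o,\qquad B^+=\{u\ge c^+-\eta\}\ni o'.
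$$
Translates of $B$ may cross, and when $\ker\pi$ is infinite, Lemma \ref{cross} says nothing about infinitely many of them. The next lemma removes all crossings.

\begin{lem}\label{ann}
There are an annulus $A$ and an element $h\in Q$ such that $A<hA$, no two translates of $A$ cross, each side of $A$ contains a vertex, and $A^\pm\subseteq B^\pm$.
\end{lem}

\begin{proof}
Let $F=F(\eta/2)$. For any real $c$, we have $|u-c|\ge\eta$ on at least one side of $B$. Hence, by Lemma \ref{cross}, $B$ and $\gamma B$ do not cross if $\pi(\gamma)\notin F$. For all large $n$, Lemmas \ref{cross} and \ref{NS} also show that every $y\in Y$ satisfies $u(y)\ge c^+-\eta$ or $u(\gamma_n^{-1}y)\le c^-+\eta$. That is, $B<\gamma_nB$.

Let $m=|F|+1$. Put $\lambda_1=1$ and $\lambda_{i+1}=\lambda_i\gamma_{n_i}$ for $1\le i\le m$. Choosing the $n_i$ successively and large enough, we ensure that $\lambda_1B<\dots<\lambda_{m+1}B$ and that the elements $\pi(\lambda_i)$ are distinct. Set
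$$
A=(B^-,\lambda_mB^+),\qquad h=\lambda_{m+1}.
$$
Then $A<hA$, and $A^\pm\subseteq\lambda_iB^\pm$ for all $i\le m$. For any $k\in Q$ there is $i\le m$ with $\pi(k\lambda_i)\notin F$. The annuli $B$ and $k\lambda_iB$ do not cross, and hence neither do $A$ and $kA$.
\end{proof}

From now on, chains consist of annuli of the form $\pm kA$ with $k\in Q$. For vertices $x,y$ of $Y$, let $d_0(x,y)$ be the supremum of the lengths of chains all of whose members separate $x$ from $y$. Put $d(x,y)=d_0(x,y)+1$ if $x\ne y$, and $d(x,x)=0$. Similar metrics appear in \cite{Bow,PSZ}.

\begin{lem}\label{metric}
The function $d$ is a $Q$-invariant metric satisfying the hypothesis of Theorem \ref{Lang}.
\end{lem}

\begin{proof}
Invariance and symmetry are clear. To see that $d_0$ is finite, join $x$ to $y$ by an edge path $\omega$, and let $A_1<\dots<A_n$ separate $x$ from $y$, where $A_i=\pm k_iA$. The function $u_{k_i}$ is $1$-Lipschitz along $\omega$, so the part of $\omega$ outside $k_iB^-\cup k_iB^+$ has length at least $2\eta$. This part lies in $Y\setminus(A_i^-\cup A_i^+)$, and these sets are pairwise disjoint. Thus $2\eta n$ is at most the length of $\omega$.

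Given a chain and a point $z$, there is an index $j$ such that $z\in A_i^+$ for $i<j$ and $z\in A_i^-$ for $i>j$. It follows that $d_0(x,y)\le d_0(x,z)+d_0(z,y)+1$, so $d$ is a metric.

Now take vertices $x,y,z,w$ and chains $\mathcal C$ and $\mathcal C'$ realizing $d_0(x,y)$ and $d_0(z,w)$. After deleting at most two members from each chain, we may assume that each of the four vertices lies in a side of each remaining annulus. Since annuli do not cross, the partitions $xz|yw$ and $xw|yz$ cannot both occur among them. Interchanging $z$ and $w$ if necessary, assume that $xw|yz$ does not occur.

Split $\mathcal C$ into the initial segment $\mathcal C_1$ of annuli with $w$ in the positive side and the remainder $\mathcal C_2$. Split $\mathcal C'$ into the initial segment $\mathcal C_1'$ of annuli with $y$ in the positive side and the remainder $\mathcal C_2'$. The four vertices lie in the following sides, where a dot means that either side is possible:
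$$
\begin{array}{c|cccc}
 & x&y&z&w\\ \hline
\mathcal C_1&-&+&\cdot&+\\
\mathcal C_2&-&+&-&-\\
\mathcal C_1'&\cdot&+&-&+\\
\mathcal C_2'&-&-&-&+
\end{array}
$$
All members of $\mathcal C_1$ and $\mathcal C_2'$ separate $x$ from $w$. Let $P\in\mathcal C_1$ and $R\in\mathcal C_2'$. Then $x\in P^-\cap R^-$, $y\in P^+\cap R^-$ and $w\in P^+\cap R^+$, so $P^-\cap R^+=\emptyset$. If $P_0<P$ and $R<R_0$, the sets $Y\setminus P_0^+\subseteq P^-$ and $Y\setminus R_0^-\subseteq R^+$ are disjoint, which means that $P_0<R_0$. Therefore $\mathcal C_1$ without its last member, followed by $\mathcal C_2'$ without its first member, is a chain. Hence
$$
d_0(x,w)\ge|\mathcal C_1|+|\mathcal C_2'|-2.
$$
The same argument gives $d_0(z,y)\ge|\mathcal C_1'|+|\mathcal C_2|-2$. Adding, we get
$$
d_0(x,y)+d_0(z,w)\le d_0(x,w)+d_0(z,y)+8,
$$
and the lemma follows with $C=10$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{action}]
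By Lemma \ref{metric} and Theorem \ref{Lang}, the action of $Q$ on the vertices of $Y$ extends to a hyperbolic space. If $x\in A^-$ and $y\in A^+$ are vertices, the chain $A<hA<\dots<h^nA$ separates $x$ from $h^ny$. Hence $h$ is loxodromic.

Let $\e>0$, and let $x,y$ be vertices with $n=d_0(x,y)>2\e+3$. We claim that the set
$$
K=\{k\in Q\mid d(x,kx)\le\e,\ d(y,ky)\le\e\}
$$
has finite image in $G$. Let $A_1<\dots<A_n$ separate $x$ from $y$, and fix $j$ with $\e+1<j<n-\e$. Let $k\in K$. If $k^{-1}x\notin A_j^-$, then $A_1,\dots,A_{j-1}$ separate $x$ from $k^{-1}x$, contrary to $d(x,k^{-1}x)\le\e$. Thus $k^{-1}x\in A_j^-$, and similarly $k^{-1}y\in A_j^+$. So $kA_j$ separates $x$ from $y$. Writing $A_j=\pm\lambda A$, we obtain
$$
|u_{k\lambda}(x)-u_{k\lambda}(y)|\ge2\eta .
$$
By (\ref{flat}), this leaves finitely many possibilities for $\pi(k\lambda)$, which proves the claim. The WPD condition does not depend on the base point, so every loxodromic element is WPD modulo $\ker\pi$.

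Suppose that the action is not of general type. Replacing $h$ with $h^{-1}$ if necessary, we may assume that a subgroup $Q_0\ni h$ of index at most $2$ fixes the attracting endpoint of $h$. Take $\e$ from (\ref{ray}), and form the set $K$ for $x=o$ and $y=h^lo$, with $l$ so large that $\pi(K)$ is finite. Let $k_1,\dots,k_r\in Q_0$ have images in distinct right cosets of $\langle\pi(h)\rangle$. By (\ref{ray}), for large $j$ the elements $h^{-j}h^{m(k_i)}k_ih^j$ all belong to $K$. Their images in $G$ are distinct, so $r\le|\pi(K)|$. Thus $G$ is virtually cyclic, contrary to Theorem \ref{PT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
(a) Take $(Q,Y)=(G,X)$. If $(*)$ held, then $G$ would be acylindrically hyperbolic by Proposition \ref{action} and Theorem \ref{AH}. So $(*)$ fails.

For an edge loop $\alpha$ in $X$, let $T_\alpha$ be the set of regular $t$ such that $\alpha$ crosses $\tau_t$ exactly once. It is a Borel set, since for a regular $t$ the condition that $\tau_t$ meets a given edge is open. There are countably many edge loops, so some $T_\alpha$ has positive measure $\mu$. By (\ref{l2}) and (\ref{area}), we can fix $g\in G$ such that
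$$
{\rm Area}(D_g)+\osc_{g\alpha}f+\osc_\alpha(gf)<\mu^2 .
$$
Consequently, there is a positive measure set of pairs $(s,t)\in T_\alpha\times T_\alpha$ satisfying
\begin{equation}\label{st}
(s,t)\notin D_g,\qquad s\notin f(g\alpha),\qquad t\notin(gf)(\alpha).
\end{equation}

Let $C$ be a finite connected subcomplex of $X$ and let $k\in G$. The complex $kC$ meets both level sets $\{f=s\}$ and $\{gf=t\}$ exactly when $(s,t)$ lies in the rectangle $f(kC)\times(gf)(kC)$. By (\ref{l2}) and the Cauchy--Schwarz inequality, the total area of these rectangles is
$$
\sum_{k\in G}\osc_{kC}f\cdot\osc_{g^{-1}kC}f<\infty .
$$
There are countably many $C$. By the Borel--Cantelli lemma, we can therefore choose $(s,t)\in T_\alpha\times T_\alpha$ satisfying (\ref{st}) such that, for every $C$, only finitely many translates $kC$ meet both of the tracks
$$
\sigma_1=\tau_s,\qquad\sigma_2=g\tau_t .
$$

By (\ref{st}), the tracks $\sigma_1$ and $\sigma_2$ are disjoint. Moreover, $\alpha$ crosses $\sigma_1$ once and misses $\sigma_2$, while $g\alpha$ crosses $\sigma_2$ once and misses $\sigma_1$. Assign to an edge path the word in $x_1^{\pm1},x_2^{\pm1}$ that lists, in order and with signs, its crossings with $\sigma_1$ and $\sigma_2$. The two tracks meet a triangle in at most two disjoint segments, so the boundary of every triangle reads a freely trivial word. We obtain a homomorphism
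$$
\psi_0\colon N=\pi_1(X,a)\to F(x_1,x_2).
$$
Its image contains conjugates of $x_1$ and $x_2$, so it is a non-cyclic free group. Let $\psi$ be the composition of $\psi_0$ with an epimorphism from this image onto $F_2$.

A finitely generated subgroup $L\le N$ is represented by loops in a finite connected subcomplex $C\ni a$. If $\gamma\in\Gamma$ has image $k$ in $G$, then, up to a change of base point, $\gamma L\gamma^{-1}$ is represented by loops in $kC$. For all but finitely many $k$, the complex $kC$ misses $\sigma_1$ or $\sigma_2$. In that case $\psi_0(\gamma L\gamma^{-1})$ is conjugate into $\langle x_2\rangle$ or $\langle x_1\rangle$. This proves (a).

(b) Let $\theta\colon N\to S$ be the composition of $\psi$ with an epimorphism $F_2\to S$. Put $M_0=\ker\theta$, let $\mathcal M$ be the set of $\Gamma$-conjugates of $M_0$, and let $M$ be their intersection. Then $N/M$ embeds in $\prod_{M'\in\mathcal M}N/M'$, and each factor is isomorphic to $S$.

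Every $\nu\in[N,N]$ lies in $[L,L]$ for some finitely generated $L\le N$. By (a), we have $\nu\in\gamma^{-1}M_0\gamma$ for all $\gamma$ outside finitely many cosets of $N$. Hence the image $P$ of $[N,N]$ in $\Gamma/M$ is contained in the direct sum $\bigoplus_{M'\in\mathcal M}N/M'$. Since $S$ is perfect, we can fix $\nu\in[N,N]\setminus M_0$. Applying the previous observation to $\nu$, we see that the normalizer of $M_0$ has finite image in $G$. As $G$ is infinite, so is $\mathcal M$.

Let $M_0,M_1,\dots,M_r$ be the members of $\mathcal M$ that do not contain $\nu$. They are distinct normal subgroups of $N$ with non-abelian simple quotients, so $N$ maps onto $N/M_0\times\dots\times N/M_r$. Choose $\nu'\in N$ lying in $M_1,\dots,M_r$ such that $\theta(\nu')$ does not commute with $\theta(\nu)$. Then $[\nu,\nu']$ is non-trivial in the coordinate $N/M_0$ and trivial in all other coordinates. Its $N$-conjugates generate the whole summand $N/M_0$. Since $P$ is normal in $\Gamma/M$, it contains every summand, and so $P\cong\bigoplus_{\mathcal M}S$.
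\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) is Proposition \ref{action} for $(Q,Y)=(\Gamma,\widetilde X)$. If $G$ is acylindrically hyperbolic, then it is $SQ$-universal by Theorem \ref{AH}, and hence so is $\Gamma$. Otherwise, (b) follows from Theorem \ref{dich}(b) and Theorem \ref{simple}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The first claim follows from Theorem \ref{dich}(a). If $G$ is of type $FP_2$ over a ring $R\ne0$, then its relation module tensored with $R$ is generated over $RG$ by finitely many relators. These relators define a finitely presented cover whose kernel $N$ satisfies $R\otimes N/[N,N]=0$. Such a group $N$ does not map onto $F_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
An $SQ$-universal group contains $F_2$. If it is countable, it has uncountably many normal subgroups, since there are uncountably many isomorphism types of finitely generated groups. Thus each of the three assumptions is incompatible with the conclusion of Theorem \ref{main}.
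\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
The covering manifold has bounded geometry and is quasi-isometric to a Cayley graph of the deck group $G$. By \cite{HS}, this graph also carries a non-constant harmonic function of finite energy. This is equivalent to $\bb(G)>0$, see \cite{BV,PT}. The fundamental group of the closed manifold is a finitely presented cover of $G$, so Theorem \ref{main}(b) applies.
\end{proof}

Our argument leaves two natural questions unanswered. First, we do not know whether the words ``modulo $N$'' in Theorem \ref{main}(a) can be removed by passing to a quotient of $\Gamma$.

\begin{prob}
Let $G$ be a finitely generated group with $\bb(G)>0$. Does every finitely presented cover $\Gamma\to G$ factor through an acylindrically hyperbolic quotient of $\Gamma$?
\end{prob}

Second, the examples from \cite{Osi09,LO,OT} to which Theorem \ref{dich} applies are constructed using torsion elements of large order.

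\begin{prob}
Is every finitely generated torsion-free group with $\bb>0$ acylindrically hyperbolic?
\end{prob}

\end{document}
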